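\documentclass[11pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[shortlabels]{enumitem}
\setlist{nosep}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{hypothesis}[theorem]{Hypothesis}

\newcommand{\Aa}{\mathbb{A}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fU}{\mathfrak{U}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\sep}[1]{#1^{\mathrm{s}}}
\newcommand{\eps}{\varepsilon}

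\title{A local-global principle for bounded large fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Pseudo $T$-closed fields are defined by a local-global principle for rational
points. We show that, for rationally connected varieties, such a principle
holds automatically over every large field with finitely many separable
extensions of each degree: smooth projective separably rationally connected
varieties over such a field satisfy the Hasse principle and weak approximation
with respect to its $V$-topologies. This applies to all fields whose absolute
Galois group is a finitely generated pro-$p$ group. In characteristic zero, we
deduce a local-global principle for arbitrary finite embedding problems, and we
show that every bounded large field has a pseudo $T$-closed extension with the
same absolute Galois group, where $T$ is the theory of its localizations. We
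also prove that large $\mathrm{NSOP}_3$ fields of characteristic zero, in
particular large simple ones, are $C_1$.
\end{abstract}

\maketitle

\section{Introduction}

Many of the fields that model theory understands well share two features. They
are \emph{bounded}, meaning that they have finitely many separable extensions
of each degree, and the existence of rational points on their varieties is
decided locally. The pseudo-finite fields of Ax \cite{Ax} are pseudo
algebraically closed (PAC), so there is no local condition at all. In pseudo
real closed fields \cite{Pre} and pseudo $p$-adically closed fields \cite{HJ},
the local conditions come from orders and $p$-adic valuations.

Montenegro and Rideau-Kikuchi \cite{MR} gather these examples in the class of
pseudo $T$-closed fields. When the local fields are Henselian, they show that
the relevant ones are the \emph{localizations} $K_\tau$, where $\tau$ is a
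$V$-topology on $K$ and $K_\tau$ is the relative separable closure of $K$ in
its $\tau$-completion. Under a finiteness hypothesis, they deduce weak
approximation from the local-global principle, and they compute the burden of
the bounded perfect examples.

In that work, the local-global principle is an assumption. Several conjectures
suggest that it should instead be a consequence of tameness, or even of
boundedness. Infinite simple fields have been conjectured to be bounded and PAC
(see \cite{PW}). Koenigsmann conjectures that infinite bounded fields are large
\cite{JK}. The elementary type conjecture (see \cite{Efr}) predicts that
finitely generated maximal pro-$p$ Galois groups are assembled from local
pieces. This leads to two questions:
\begin{itemize}
\item Does a bounded field satisfy a local-global principle with respect to its
own localizations?
\item Is its absolute Galois group that of a pseudo $T$-closed field?
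\end{itemize}

The closest earlier results concern simple fields. Pillay, Scanlon and Wagner
\cite{PSW} prove that Severi--Brauer varieties over supersimple fields have
rational points. Pillay and Walsberg \cite{PW} extend this to perfect large
simple fields, and they show that every large simple field has the absolute
Galois group of a bounded PAC field. In an appendix to that paper, Dittmann
shows that large $\mathrm{NSOP}_\infty$ fields have separably closed
Henselizations. Kaplan, Matthews and Walsberg \cite{KMW} show that large rosy
fields are bounded and dense in their real closures.

We answer the first question for all bounded large fields and all separably
rationally connected varieties, with no model theoretic hypothesis. Such a
variety has a rational point as soon as it has one in every Henselization and
every real closure, and its rational points are then dense in any finite product
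of its sets of local points (Theorem \ref{main}). The field may be imperfect
and may have infinitely many localizations that are not separably closed. In
characteristic zero, the theorem covers smooth Fano varieties and smooth
compactifications of homogeneous spaces of connected linear groups. It yields a
positive answer to the second question for large fields of characteristic zero
(Theorem \ref{PTC ext}). Independently of boundedness, we show that a large
field over which some separably rationally connected variety has no point has
$\mathrm{SOP}_3$ (Theorem \ref{SOP3}). So large simple fields of characteristic
zero are $C_1$.

We do not obtain the principle for arbitrary varieties, which would imply that
large simple fields are PAC, and we do not remove the largeness hypothesis.

The geometric input is the smoothing of rational curves of Koll\'ar, Miyaoka
and Mori, as adapted to large fields by Koll\'ar \cite{Kol99,Kol04}. We apply
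it to degenerations modeled on the curves $f(y)f(y')=c$ of the Frey--Prestel
theorem (see \cite[Section~11.5]{FJ}), variants of which also appear in
\cite{MR}. Assembling a point from data on the components of a degenerate curve
is in the spirit of patching \cite{HHK}. The main step of this text is to turn
the failure of this gluing into a valuation. We pass to a maximal separable
algebraic extension over which the problem has no solution, and we multiply an
element by the powers of an infinitesimal. Boundedness forces the resulting
sequence to tend to $0$ or to $\infty$, in a sense related to the \'etale open
topology of \cite{JTWY}. The elements for which it tends to $0$ form a
Henselian valuation ring.

\medskip

Section \ref{prelim} collects what we need about large fields, $V$-topologies
and rational curves. In section \ref{gluing}, we prove the gluing result and
apply it to $\mathrm{NSOP}_3$ fields. In section \ref{adapted}, we show that
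gluing respects local conditions. In section \ref{LGP}, we construct the
valuation and prove the main theorem. Section \ref{Galois} contains the
consequences for absolute Galois groups.

\section{Preliminaries}\label{prelim}

\subsection{Bounded and large fields}

We write $\sep{K}$ for the separable closure of a field $K$ and $\Gal(K)$ for
its absolute Galois group. If $K$ is bounded and $K\preccurlyeq\KK$, then
$\sep{\KK}=\KK\otimes_K\sep{K}$, and we identify $\Gal(\KK)$ with $\Gal(K)$.
For a closed subgroup $H$, the fixed fields are denoted $K^H$ and
$\KK^H=\KK\otimes_K K^H$.

A field $K$ is \emph{large} if every smooth curve over $K$ with a rational
point has infinitely many. This is an elementary property, it passes to
algebraic extensions, and it is equivalent to $K$ being existentially closed in
$K((t))$ \cite{Pop}. Let $K[t]^h$ be the Henselization of $K[t]$ at the ideal
$(t)$. If $K$ is large, $K[t]^h$ therefore embeds over $K$ in any
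$|K|^+$-saturated elementary extension. If $F$ is a separable algebraic
extension of $K$, then $K[t]^h\otimes_K F$ is a Henselian local ring with
residue field $F$.

\subsection{$V$-topological fields}

A $V$-topology $\tau$ on $K$ is the topology induced by a non-trivial valuation
or absolute value, which we write multiplicatively as $|\cdot|$. We fix an
extension of $|\cdot|$ to $\sep{K}$. The localization $K_\tau$ is then the
closure of $K$ in $\sep{K}$, and we set $G_\tau=\Gal(K_\tau)$.

\begin{fact}\label{val facts}
\begin{enumerate}
\item \textup{(Stone, \cite[Theorem~4.1]{PZ})} If $\tau_1,\ldots,\tau_n$ are
distinct $V$-topologies on $K$, then $K$ is dense in $\prod_i K_{\tau_i}$.
\item \textup{(F.~K.~Schmidt, \cite[Theorem~4.4.1]{EP})} A field which is
Henselian for two independent non-trivial valuations is separably closed. So
the decomposition groups of two such valuations of $\sep{K}$ intersect
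trivially.
\end{enumerate}
\end{fact}

\begin{notation}\label{star}
Let $K$ be bounded. We name all relations on $\sep{K}$ and take a sufficiently
saturated elementary extension. The interpretation of a set $S$ in this
extension is denoted $S^\star$, and $\KK=K^\star$. For a $V$-topology $\tau$,
let $v_\tau$ be the valuation on $(\sep{K})^\star$ whose ring is
\[\{x : |x|\leq|c|\text{ for some }c\in K\}.\]
It is trivial on $\sep{K}$, non-trivial on $\KK$, and it induces the same
topology as $|\cdot|$. We write it additively.
\end{notation}

\begin{lemma}\label{local}
Let $K$ be bounded and let $\tau$ be a $V$-topology on $K$.
\begin{enumerate}
\item The decomposition group over $\KK$ of any non-trivial coarsening $w$ of
$v_\tau|_{\sep{\KK}}$ is $G_\tau$. In other words, the Henselization of
$(\KK,w)$ is $\KK K_\tau$.
\item The field $(K_\tau^\star,v_\tau)$ is Henselian and the restriction
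$\Gal(K_\tau^\star)\to G_\tau$ is an isomorphism. In particular, the topology
of $K_\tau$ is Henselian.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Any $\alpha\in K_\tau$ is in the closure of $\KK$. The decomposition group
acts by homeomorphisms, so it fixes $\alpha$. Conversely, assume that
$\alpha\in\sep{K}$ lies in the Henselization. This extension is immediate, so
$w(a-\alpha)>0$ for some $a\in\KK$. Then $|a-\alpha|<|c|$ for all $c\in
K^\times$ and, by elementarity, $\alpha$ is in the closure of $K$.

(2) The field $K_\tau^\star$ is closed in the separably closed field
$(\sep{K})^\star$, so it is relatively separably closed in its completion. That
completion is also the completion of the Henselian field $\KK K_\tau$. It is
thus Henselian and, by Krasner's lemma, it has the same absolute Galois group
as $\KK K_\tau$. Both assertions follow.
\end{proof}

\subsection{Rationally connected varieties}

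Let $X$ be a smooth projective geometrically integral variety of positive
dimension over a field $F$, with tangent bundle $\cT$. A morphism
$\rho:\Pp^1\to X$ is \emph{very free} if $\rho^*\cT$ is ample, or equivalently
if $H^1(\Pp^1,\rho^*\cT(-2))=0$. We say that $X$ is \emph{separably rationally
connected} (SRC) if it has a very free curve over the algebraic closure of $F$.
In this text, SRC varieties are always smooth and projective. In characteristic
zero, they are exactly the smooth projective rationally connected varieties.

\begin{definition}
Let $L$ be an extension of $F$. Two points $x,x'\in X(L)$ are \emph{linked over
$L$} if there is a very free $\rho$ over $L$ with $\rho(0)=x$ and
$\rho(\infty)=x'$.
\end{definition}

If $\rho$ is very free over $L$, then any two points of $\rho(\Pp^1(L))$,
distinct or not, are linked over $L$: compose $\rho$ with a suitable
non-constant endomorphism of $\Pp^1$.

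\begin{fact}[{\cite[II.3.5 and IV.3.9]{Kol96}}]\label{ev}
If $X$ is SRC, the morphism $\rho\mapsto(\rho(0),\rho(\infty))$ from the scheme
of very free curves to $X\times X$ is smooth and surjective. In particular, any
two points of $X(\sep{F})$ are linked over $\sep{F}$.
\end{fact}

An \emph{\'etale neighborhood of $0$} over $F$ is an \'etale morphism
$U\to\Aa^1_F$ together with a point $u\in U(F)$ above $0$.

\begin{fact}[{\cite[II.1.7]{Kol96}}]\label{deform}
Let $Z\to\Aa^1_F$ be a flat projective family of curves without embedded
points. Let $S\subseteq Z$ be a closed subscheme, possibly empty, which is
finite flat over $\Aa^1$ and along which $Z\to\Aa^1$ is smooth. Let
$\sigma:S\to X$ and $\psi_0:Z_0\to X$ agree on $S_0$, and assume that
$H^1(Z_0,\psi_0^*\cT(-S_0))=0$. Then the relative scheme of morphisms extending
$\sigma$ is smooth over $\Aa^1$ at $\psi_0$. Hence there are an \'etale
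neighborhood $(U,u)$ of $0$ and a morphism $Z\times_{\Aa^1}U\to X$ which extends
$\sigma$ and is equal to $\psi_0$ above $u$.
\end{fact}

\section{Gluing rational curves}\label{gluing}

In this section, $F$ is a large field and $X$ is an SRC variety over $F$. We
identify finite \'etale $F$-schemes with finite $\Gal(F)$-sets. The first lemma
is essentially due to Koll\'ar \cite{Kol99,Kol04}. We include a proof of the
form we need.

\begin{lemma}\label{comb}
Let $x\in X(F)$, let $D$ be a finite \'etale $F$-scheme and let $a:D\to X$.
Assume that $a(d)$ is linked to $x$ over $F(d)$, for every $d\in D$. Then there
are a very free $\rho:\Pp^1_F\to X$ and a morphism $e:D\to\Aa^1$ such that
$\rho(0)=x$ and $\rho\circ e=a$.
\end{lemma}

\begin{proof}
By Fact \ref{ev}, we may enlarge $D$ and assume that it is not empty. As $F$ is
infinite, there is a closed embedding $e:D\to\Aa^1\smallsetminus\{0\}$. Let $Z$
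be the blow-up of $\Pp^1\times\Aa^1$ along $D\times\{0\}$, with exceptional
divisor $E$. Let $S$ be the strict transform of $(\{0\}\cup D)\times\Aa^1$,
mapped to $X$ by $x$ and $a$. The fiber $Z_0$ is the union of a line $C$ and of
$E\simeq\Pp^1_D$. Choose coordinates so that $E$ meets $C$ at $0$ and $S$ at
$\infty$. Let $\psi_0$ contract $C$ to $x$ and be given on $E$ by the linking
curves.

A vector bundle $\mathcal{F}$ on $Z_0$ is an extension of $\mathcal{F}|_C$ by
$\mathcal{F}|_E(-1)$. Consider
\[\mathcal{F}_1=\psi_0^*\cT(-S_0)\quad\text{and}\quad
\mathcal{F}_2=\psi_0^*\cT\otimes\cO_Z\bigl(E-2(\{0\}\times\Aa^1)\bigr).\]
In both cases, $\mathcal{F}|_E(-1)$ is an ample bundle twisted by $\cO(-2)$. On
$C$, we obtain sums of copies of $\cO(-1)$ and of $\cO(\deg D-2)$ respectively.
So $H^1(\mathcal{F}_1)=H^1(\mathcal{F}_2)=0$. By Fact \ref{deform}, $\psi_0$
deforms over an \'etale neighborhood $(U,u)$. By semicontinuity applied to
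$\mathcal{F}_2$, on some Zariski neighborhood of $u$, the points that are not
above $0$ give very free curves. By largeness, one of these points is rational.
\end{proof}

Taking for $D$ the empty set, and then two rational points, we see that being
linked is an equivalence relation over any large field.

\begin{definition}
A \emph{cover} is a finite flat surjective morphism $\phi:Y\to\Pp^1_F$. We
write $Y_0$ and $Y_\infty$ for its scheme theoretic fibers above $0$ and
$\infty$. Its set of \emph{poles} is the $\Gal(F)$-set $I$ of geometric points
of $Y_\infty$. There is a canonical morphism $Y_\infty\to I$.

A \emph{gluing datum} consists of two covers $\phi:Y\to\Pp^1$ and
$\phi':Y'\to\Pp^1$, with sets of poles $I$ and $J$, and of equivariant maps
$a:I\to X(\sep{F})$ and $b:J\to X(\sep{F})$, such that $a(i)$ and $b(j)$ are
linked over $F(i,j)$ for all $i\in I$ and $j\in J$.
\end{definition}

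Let $\mu(y,y')$ be either $yy'$ or $y+y'$. The equation $t\mu(y,y')=1$ defines
a flat family of curves of bidegree $(1,1)$ in $\Pp^1\times\Pp^1$, parametrized
by $t\in\Aa^1$. Let $Z^\mu\subseteq Y\times Y'\times\Aa^1$ be its inverse
image. It is flat and projective over $\Aa^1$, with Cohen--Macaulay fibers. Its
fiber above $0$ does not depend on $\mu$:
\[Z_0=Z'\cup Z'',\quad\text{where }Z'=Y_\infty\times Y'\text{ and }
Z''=Y\times Y'_\infty.\]

\begin{proposition}\label{glue}
For every gluing datum, there is a morphism $\psi_0:Z_0\to X$ such that:
\begin{enumerate}
\item for both choices of $\mu$, there are an \'etale neighborhood $(U,u)$ of
$0$ and a morphism $\psi:Z^\mu\times_{\Aa^1}U\to X$ equal to $\psi_0$ above
$u$;
\item for every extension $\kappa$ of $F$ and every $z\in Z_0(\kappa)$, the
point $\psi_0(z)$ is linked over $\kappa$ either to $a(i)$ for some $i\in
I(\kappa)$, or to $b(j)$ for some $j\in J(\kappa)$.
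\end{enumerate}
\end{proposition}

\begin{proof}
The scheme $Z_0$ is a flat pullback of the union of two lines. So it is
obtained by gluing $Z'$ and $Z''$ along $\Delta=Y_\infty\times Y'_\infty$, and
the ideal of $Z'$ in $Z_0$ is $\cO_{Z''}(-\Delta)$.

Fix a closed point $j$ of $J$ and work over $F(j)$. Lemma \ref{comb} gives a
very free $\rho_j$ and $e:I\to\Aa^1$ with $\rho_j(0)=b(j)$ and $\rho_j\circ
e=a$. The bundle $\cO(Y_0)=\phi^*\cO(1)$ is ample. So, for $m$ large, there is
a section $s$ of $\cO(mY_0)$ which generates it along $Y_0$ and whose
restriction to $Y_\infty$ is the function $Y_\infty\to I\to\Aa^1$. Then
$h_j=(s:1)$ is a morphism $Y\to\Pp^1$ with $h_j^*\cO(1)=\phi^*\cO(m)$. The
bundle $(\rho_j h_j)^*\cT(-Y_\infty)$ is a sum of bundles $\phi^*\cO(nm-1)$ with
$n\geq1$. Its $H^1$ vanishes for $m$ large.

As $j$ varies, the maps $\rho_jh_j$ define a morphism $Z''\to Y\times J\to X$.
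Its restriction to $\Delta$ is the composition of $\Delta\to I$ with $a$.

For a closed point $i$ of $I$, choose a very free $\rho_i$ over $F(i)$ with
$\rho_i(0)=a(i)$. Construct $h_i:Y'\to\Pp^1$ in the same way, starting from the
zero function on $Y'_\infty$. We obtain a morphism $Z'\to I\times Y'\to X$ with
the same restriction to $\Delta$. Let $\psi_0$ be the glued morphism.

By flat base change, both $\psi_0^*\cT|_{Z''}(-\Delta)$ and $\psi_0^*\cT|_{Z'}$
have vanishing $H^1$. So $H^1(Z_0,\psi_0^*\cT)=0$, and (1) follows from Fact
\ref{deform}. A point $z\in Z''(\kappa)$ determines some $j\in J(\kappa)$, and
both $\psi_0(z)$ and $b(j)$ lie in $\rho_j(\Pp^1(\kappa))$. The same holds on
$Z'$, which proves (2).
\end{proof}

\begin{notation}
A polynomial $f$ over $F$ is \emph{admissible} if it is monic, separable,
irreducible and of degree at least $2$. Let $\phi_f:\Pp^1\to\Pp^1$ be the cover
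$y\mapsto y/f(y)$. Its poles are the roots of $f$, it sends $0$ to $0$ and it
is \'etale there. For a regular extension $\FF$ of $F$, we set
\[B_f=B_f(\FF)=\{y/f(y):y\in\FF\}.\]
\end{notation}

\begin{remark}\label{Bf}
Let $v$ be a valuation on $\FF$ which is trivial on $F$. Then $B_f$ is
contained in the valuation ring if and only if $f$ has no root in the residue
field. If $v$ is Henselian, then $B_f$ contains the maximal ideal.
\end{remark}

\begin{example}\label{fg}
Let $f$ be admissible, with set of roots $I$, and let $a:I\to X(\sep{F})$ be
equivariant. By Fact \ref{ev}, there is a finite Galois extension $L$ of $F$
that splits $f$ and over which all the $a(i)$ are linked. Let $g$ be the
minimal polynomial of a generator of $L$, with set of roots $J$. As $\Gal(L/F)$
acts freely on $J$, there is an equivariant map $\pi:J\to I$. Then
$(\phi_f,\phi_g,a,a\circ\pi)$ is a gluing datum.
\end{example}

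Recall that a theory has $\mathrm{SOP}_3$ if, in some model, there are a
definable binary relation $R$ on tuples without $3$-cycles and a sequence
$(c_i)_{i<\omega}$ with $R(c_i,c_j)$ for all $i<j$. Simple theories do not have
$\mathrm{SOP}_3$ \cite{She}.

\begin{theorem}\label{SOP3}
Let $F$ be a large field whose theory is $\mathrm{NSOP}_3$. Then every SRC
variety over $F$ has a rational point.
\end{theorem}

\begin{proof}
Assume that $X(F)=\emptyset$. A point of $X(\sep{F})$ provides an admissible
$f$ and an equivariant map $a$ on its roots. Let $g$ be as in Example \ref{fg}.
Embed $F[t]^h$ in some $\FF\succcurlyeq F$ and let $\eps$ be the image of $t$.
For $k\geq1$, the element $\eps^k$ lifts to every \'etale neighborhood of $0$,
by Hensel's lemma. So $\eps^k\in B_f\cap B_g$. Moreover, by Proposition
\ref{glue}, the curve $\eps^k\phi_f(y)\phi_g(y')=1$ maps to $X$ over $\FF$.
Since $X(\FF)=\emptyset$, we have $\eps^{-k}\notin B_fB_g$.

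On $(\FF^\times)^2$, let $R((x,y),(x',y'))$ be the relation
\[x/y'\in B_f\ \wedge\ y/x'\in B_g\ \wedge\ y'/y\notin B_fB_g.\]
The sequence $c_i=(\eps^{-2i-1},\eps^{-2i})$ satisfies $R(c_i,c_j)$ for $i<j$.
If $(x_i,y_i)_{1\leq i\leq 3}$ were a cycle, its first two edges would give
$y_1/y_3=(x_2/y_3)(y_1/x_2)\in B_fB_g$, which its third edge forbids.
\end{proof}

\begin{corollary}
Large $\mathrm{NSOP}_3$ fields of characteristic zero are $C_1$. In particular,
this holds for large simple fields of characteristic zero.
\end{corollary}

\begin{proof}
In characteristic zero, a hypersurface of degree at most $n$ in $\Pp^n$
contains a geometrically integral rationally connected subvariety defined over
the base field \cite[Theorem~1.2]{HX}. If this subvariety is not a point, apply
Theorem \ref{SOP3} to a resolution of its singularities.
\end{proof}

\section{Local conditions}\label{adapted}

From now on, $K$ is a bounded large field, $\Gamma=\Gal(K)$, $\KK$ is as in
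Notation \ref{star} and $X$ is an SRC variety over $K$.

\begin{notation}\label{data}
Fix distinct $V$-topologies $\tau_1,\ldots,\tau_r$ on $K$ with
$G_{\tau_i}\neq1$, and points $x_i\in X(K_{\tau_i})$. We allow $r=0$. Let
$\Lambda$ be the disjoint union of the compact $\Gamma$-spaces
$\Gamma/G_{\tau_i}$. For $\lambda=\gamma G_{\tau_i}$, we set
\[G_\lambda=\gamma G_{\tau_i}\gamma^{-1},\qquad x_\lambda=\gamma x_i,\qquad
v_\lambda=v_{\tau_i}\circ\gamma^{-1}.\]
By Lemma \ref{local}, $v_\lambda$ is a well-defined valuation on $\sep{\KK}$
with decomposition group $G_\lambda$.
\end{notation}

\begin{lemma}\label{disjoint}
If $\lambda\neq\lambda'$, then $G_\lambda\cap G_{\lambda'}=1$.
\end{lemma}

\begin{proof}
By Fact \ref{val facts}.(2), it suffices to show that $v_\lambda$ and
$v_{\lambda'}$ are independent. Write $\lambda=\gamma G_{\tau_i}$ and
$\lambda'=\gamma'G_{\tau_{i'}}$, and assume that there is a common non-trivial
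coarsening $w$. The two valuations induce the same topology on $\KK$, so
$i=i'$. Now $w\circ\gamma$ and $w\circ\gamma'$ are coarsenings of $v_{\tau_i}$
that agree on $\KK$, hence on $\sep{\KK}$. By Lemma \ref{local},
$\gamma^{-1}\gamma'\in G_{\tau_i}$, that is, $\lambda=\lambda'$.
\end{proof}

\begin{definition}
Let $H\leq\Gamma$ be closed. A point $x\in X(K^H)$ is \emph{adapted} to $H$ if
it is linked to $x_\lambda$ over $K^{G_\lambda}$ whenever $G_\lambda\leq H$. We
say that $H$ is \emph{good} if there is such a point, and \emph{bad} otherwise.
\end{definition}

A point adapted to $H$ is adapted to every closed subgroup of $H$, and the
notion is compatible with conjugation. The trivial group is good.

\begin{lemma}\label{descent}
Assume that some $p\in X(\KK^H)$ is linked to $x_\lambda$ over
$\KK^{G_\lambda}$ whenever $G_\lambda\leq H$. Then $H$ is contained in a good
open subgroup. In particular, this holds for every good $H$.
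\end{lemma}

\begin{proof}
Let $N_0$ be the stabilizer of $p$, which is open. Let $\Lambda'$ be the set of
$\lambda$ such that $G_\lambda\leq N_0$ and $p$ is linked to $x_\lambda$ over
$\KK^{G_\lambda}$. It is a union of $N_0$-orbits, so it is open. For $N$ open
with $H\leq N\leq N_0$, the set $\Lambda_N=\{\lambda:G_\lambda\leq N\}$ is a
finite union of $N$-orbits, so it is closed. The intersection of the
$\Lambda_N$ is contained in $\Lambda'$. By compactness, one of them is.

Choose representatives $\lambda_1,\ldots,\lambda_m$ of the $N$-orbits in this
$\Lambda_N$. Then $p$ is linked to $x_{\lambda_l}$ over $\KK L_l$, for some
finite extension $L_l$ of $K^N$ fixed by $G_{\lambda_l}$. The existence of a
point of $X(\KK^N)$ and of such linking curves, of given degrees, is a first
order statement over $K$. So some $x\in X(K^N)$ is linked to each
$x_{\lambda_l}$ over $L_l$. Conjugating by $N$, we see that $x$ is adapted to
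$N$.
\end{proof}

\begin{lemma}\label{epsilon}
There is a $K$-embedding $K[t]^h\to\KK$ which sends the maximal ideal into the
maximal ideal of every $v_{\tau_i}$.
\end{lemma}

\begin{proof}
We may assume that $r>0$. By Fact \ref{val facts}.(1) and saturation, there is
$c\in\KK^\times$ with $v_{\tau_i}(c)>0$ for all $i$. Let $K_1\preccurlyeq\KK$ be
a small subfield containing $K(c)$. Embed $K_1[t]^h$ in $\KK$ over $K_1$, with
$t\mapsto\delta$. Let $g$ be the minimal polynomial of a generator of a finite
Galois extension of $K$ contained in none of the $K_{\tau_i}$, and let
$\eps=c\delta/g(\delta)$. By Lemma \ref{local} and Remark \ref{Bf}, we have
$v_{\tau_i}(\eps)>0$. Also, $\eps$ is a non-zero element of the maximal ideal of
$K_1[\delta]^h$, so $t\mapsto\eps$ extends to an embedding of $K[t]^h$.

The valuation $v_{\tau_i}$ restricts to a rank one valuation on the fraction
field of $K[\eps]^h$. Assume that it is not the natural one. Then, by Fact
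\ref{val facts}.(2), the associated Henselization is separably closed. But this
Henselization embeds in $\KK K_{\tau_i}$, which does not contain $\sep{K}$.
\end{proof}

We fix such an embedding and denote the image of $t$ by $\eps$. For a closed
subgroup $H$, the ring $R_H=K[\eps]^h\otimes_K K^H\subseteq\KK^H$ is Henselian
with residue field $K^H$, and it is dominated by the ring of every $v_\lambda$.
A gluing datum over $K^H$ is said to be \emph{adapted} if each $a(i)$ is
adapted to the stabilizer of $i$ in $H$, and likewise for each $b(j)$.

\begin{proposition}\label{glue adapted}
Let $(\phi,\phi',a,b)$ be an adapted gluing datum over $K^H$. Assume that
$\eps^k\phi(P)\phi'(P')=1$, for some $k\geq1$, $P\in Y(\KK^H)$ and $P'\in
Y'(\KK^H)$. Then $H$ is good.
\end{proposition}

\begin{proof}
Apply Proposition \ref{glue} with $\mu=yy'$. By Hensel's lemma, $\eps^k$ lifts
to a point of $U(R_H)$ that reduces to $u$. So, if $Z$ is the $R_H$-scheme
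obtained from $Z^\mu$ by setting $t=\eps^k$, we have a morphism $\psi:Z\to X$
extending $\psi_0$. Let $z=(P,P')\in Z(\KK^H)$ and $p=\psi(z)$. We check the
hypothesis of Lemma \ref{descent}.

Let $G_\lambda\leq H$. Let $A$ be the ring of $v_\lambda$ in $\KK^{G_\lambda}$
and $\kappa$ its residue field. By properness, $z$ extends to an $A$-point. Its
reduction $\bar z$ lies in $Z_0(\kappa)$, and $p$ reduces to $\psi_0(\bar z)$.
By symmetry, we may assume that $\psi_0(\bar z)$ is linked to $a(i)$ over
$\kappa$, with $i\in I(\kappa)$. As $A$ is Henselian, $i$ is rational over
$\KK^{G_\lambda}$, so $G_\lambda$ fixes $i$. By Fact \ref{ev} and Hensel's
lemma, the linking curve lifts, and $p$ is linked to $a(i)$ over
$\KK^{G_\lambda}$. Since $a(i)$ is adapted, it is linked to $x_\lambda$. We
conclude by transitivity over the large field $\KK^{G_\lambda}$.
\end{proof}

\section{The local-global principle}\label{LGP}

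An open subgroup that contains the intersection of a chain of closed subgroups
contains a member of the chain. So, by Lemma \ref{descent}, the intersection of
a chain of bad subgroups is bad. If $\Gamma$ is bad, it therefore has a minimal
bad subgroup.

\begin{hypothesis}\label{minimal}
Up to and including Proposition \ref{topology}, $H$ is a minimal bad subgroup
of $\Gamma$. We write $F=K^H$, $\FF=\KK^H$ and $B_f=B_f(\FF)$.
\end{hypothesis}

As $H\neq1$, there are admissible polynomials over $F$. Note that $F$ need not
be bounded. However, each element of $\FF$ lies in a finite extension of $\KK$,
which is bounded.

\begin{definition}
A \emph{basic set} is the image of $U(\FF)$ in $\FF$, where $(U,u)$ is an
\'etale neighborhood of $0$ over $F$. A sequence $(u_k)_{k<\omega}$ in $\FF$
\emph{tends to $0$} along a filter $\fU$ if $\{k:u_k\in W\}\in\fU$ for every
basic set $W$. It \emph{tends to $\infty$} if $(u_k^{-1})_k$ tends to $0$. When
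no filter is mentioned, we use the cofinite filter.
\end{definition}

Basic sets are closed under finite intersections, and every $B_f$ contains one.
By Hensel's lemma, every basic set contains the maximal ideal of any Henselian
local $F$-subalgebra of $\FF$.

\begin{lemma}\label{products}
For every admissible $f$ over $F$, there is an admissible $g$ such that:
\begin{enumerate}
\item $\eps^{-k}\notin B_fB_g$, for all $k\geq1$;
\item if $H$ contains no $G_\lambda$, there is a basic set $W$ that contains
the inverse of no element of $B_fB_g$ or of $B_f+B_g$.
\end{enumerate}
\end{lemma}

\begin{proof}
The stabilizer of a root of $f$ is a proper subgroup of $H$, so it is good.
Choose an adapted point and extend this choice to an equivariant map $a$ on the
roots. The gluing datum of Example \ref{fg} is then adapted, and (1) follows
from Proposition \ref{glue adapted}. If $H$ contains no $G_\lambda$, then
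$X(\FF)=\emptyset$ by Lemma \ref{descent}. So (2) follows from Proposition
\ref{glue}.(1), applied to both choices of $\mu$.
\end{proof}

The next result is the central use of boundedness.

\begin{proposition}\label{dichotomy}
Let $x\in\FF^\times$ and let $\fU$ be a non-principal ultrafilter on $\omega$.
Then $(x\eps^k)_k$ tends to $0$ or to $\infty$ along $\fU$.
\end{proposition}

\begin{proof}
Let $u$ be the class of $u_k=x\eps^k$ in the ultrapower $\FF^\fU$. The $u_k$
are distinct, so $u$ is transcendental over $F$. The extension $F\leq\FF^\fU$
is regular, so $\FF^\fU\otimes_F\sep{K}$ is a field on which $H$ acts.

This field contains a separable closure $\Omega$ of $F(u)$. Indeed, let
$Q(u,y)\in F[u,y]$ be separable of degree $n$ in $y$. Let $K'\leq F$ be a
finite extension of $K$ that contains the coefficients of $Q$ and is such that
$x\in\KK K'$. By boundedness, there is a finite separable extension $L$ of $K'$
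such that all separable polynomials of degree $n$ over $\KK K'$ split in $\KK
L$. This applies to $Q(u_k,y)$ for all but finitely many $k$. So $Q(u,y)$
splits in $\FF^\fU L$.

The group $H$ preserves $\Omega$. Its fixed field is $M=\Omega\cap\FF^\fU$, and
$\Omega=M\otimes_F\sep{K}$. Let $\Sigma_0$ and $\Sigma_\infty$ be the sets of
places of $\Omega$ above the places $u=0$ and $u=\infty$ of $F(u)$. If $H$ fixes
a point of $\Sigma_0$, then $M$ contains a Henselization of $F(u)$ at $0$. So
$u$ lifts to an $M$-point of every \'etale neighborhood of $0$ and, by \L o\'s's
theorem, $(u_k)_k$ tends to $0$ along $\fU$. Likewise, if $H$ fixes a point of
$\Sigma_\infty$, the sequence tends to $\infty$.

Assume that neither holds. By minimality of $H$, all points of
$\Sigma_0\cup\Sigma_\infty$ have good stabilizers. Each finite subextension of
$F(u)\leq M$ defines, by normalization, a cover $\phi:Y\to\Pp^1_F$. As
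$H$-spaces, $\Sigma_0$ and $\Sigma_\infty$ are the inverse limits of the sets of
geometric points of $Y_0$ and $Y_\infty$. The stabilizer of a point of the
limit is the decreasing intersection of the stabilizers of its images. So, by
Lemma \ref{descent} and compactness, there is such a cover for which all points
above $0$ and $\infty$ have good stabilizers. Choose equivariant families of
adapted points, $a$ above $\infty$ and $b$ above $0$. By Fact \ref{ev}, there
is an open subgroup $N\leq H$ such that these finitely many points are all
defined and linked over $K^N$.

By Fact \ref{val facts}.(2), $H$ acts freely on $\Sigma_\infty\times\Sigma_0$.
By compactness again, we can pass to a larger subextension of $M$, and pull back
$a$ and $b$, so that the stabilizer of every geometric point of $Y_\infty\times
Y_0$ is contained in $N$. Then $(\phi,1/\phi,a,b)$ is an adapted gluing datum.

Finally, $u$ lifts to $Y(M)$, so $u_k$ lifts to $Y(\FF)$ for infinitely many
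$k$. Choose $k<l$ and $P,P'\in Y(\FF)$ above $u_k$ and $u_l$. Then
$\eps^{l-k}\phi(P)/\phi(P')=1$. By Proposition \ref{glue adapted}, $H$ is good,
a contradiction.
\end{proof}

\begin{notation}
Let $\cO=\{x\in\FF:(x\eps^k)_k\text{ tends to }0\}$.
\end{notation}

\begin{lemma}\label{O}
\begin{enumerate}
\item For $x\in\FF^\times$, we have $x\notin\cO$ if and only if $(x\eps^k)_k$
tends to $\infty$.
\item The set $\cO$ contains $F[\eps,\eps^{-1}]$ and every $B_f$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $f$ be admissible and $g$ be as in Lemma \ref{products}. Assume that
$(x\eps^k)_k$ tends to $0$ along some non-principal ultrafilter, and to $\infty$
along some possibly different one. Then there are $k<l$ with $x\eps^k\in B_f$
and $(x\eps^l)^{-1}\in B_g$. So $\eps^{k-l}\in B_fB_g$, which is impossible.
Hence exactly one alternative of Proposition \ref{dichotomy} occurs, and it is
the same for all non-principal ultrafilters. This proves (1).

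If $x\in F[\eps,\eps^{-1}]$, then $x\eps^k$ is eventually in the maximal ideal
of $R_H$, so $x\in\cO$. If $x\in B_f\smallsetminus\cO$, then
$(x\eps^k)^{-1}\in B_g$ for some $k\geq1$. So $\eps^{-k}\in B_fB_g$, which is
again impossible.
\end{proof}

\begin{proposition}\label{no local}
The group $H$ contains no $G_\lambda$.
\end{proposition}

\begin{proof}
If $H=G_\lambda$, then $x_\lambda$ is adapted to $H$, by Lemma \ref{disjoint}.
So assume that $G_\lambda$ is a proper subgroup of $H$, and write
$v=v_\lambda$.

Since $G_\lambda\neq1$, some admissible $g$ over $F$ has no root in the
Henselian field $\KK^{G_\lambda}\supseteq\FF$. By Remark \ref{Bf}, $v$ is
non-negative on $B_g$. It follows that every $x\in\cO$ satisfies
$v(x)\geq-kv(\eps)$ for some $k$.

Now let $\alpha\in K^{G_\lambda}\smallsetminus F$, with minimal polynomial $f$
over $F$. The element $\alpha$ is in the $v$-closure of $\KK$. By saturation,
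there is $y\in\KK$ with $v(y-\alpha)>kv(\eps)$ for all $k$. Then
$v(y/f(y))<-kv(\eps)$ for all $k$. This contradicts $B_f\subseteq\cO$.
\end{proof}

\begin{proposition}\label{henselian}
The set $\cO$ is a Henselian valuation ring of $\FF$. It contains $F$ and does
not contain $\KK$.
\end{proposition}

\begin{proof}
Fix $f$, $g$ and $W$ as in Lemma \ref{products}, whose second part applies by
Proposition \ref{no local}. Let $x,y\in\cO$. For $k$ large, $x\eps^k\in B_f$
and $y\eps^k\in B_g$. So neither $xy\eps^{2k}$ nor $(x+y)\eps^k$ has an inverse
in $W$. By Lemma \ref{O}.(1), both $xy$ and $x+y$ are in $\cO$, which is thus an
$F$-algebra. If $x\notin\cO$, then $(x\eps^k)^{-1}\in B_f\subseteq\cO$ for some
$k$, and hence $x^{-1}\in\cO$. So $\cO$ is a valuation ring.

Let $K_1\preccurlyeq\KK$ be a small subfield containing $K(\eps)$, and embed
$K_1[t]^h$ in $\KK$ over $K_1$, with $t\mapsto\delta$. Every $\delta\eps^{-k}$
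is in the maximal ideal of the Henselian local ring $K_1[\delta]^h\otimes_KF$.
So $(\delta^{-1}\eps^k)_k$ tends to $\infty$, and
$\delta^{-1}\in\KK\smallsetminus\cO$.

The Henselization of $(\FF,\cO)$ is of the form $\FF L$, with $F\leq
L\leq\sep{K}$, and $L$ embeds over $F$ in the residue field of $\cO$. But $\cO$
contains every $B_f$ so, by Remark \ref{Bf}, no admissible polynomial has a root
in that residue field. Hence $L=F$.
\end{proof}

\begin{proposition}\label{topology}
There is a $V$-topology $\tau$ on $K$, definable in the ring language, such
that $X(K_\tau)=\emptyset$.
\end{proposition}

\begin{proof}
Let $f$ be admissible over $F$, with coefficients in a finite extension $K'\leq
F$ of $K$, and let $D=B_f\cap\KK$. Let $L$ be the compositum of the
subextensions of $K'\leq F$ of degree at most $\deg f$. It is finite over $K$.
If $x\in\KK$ and $y\in\FF$ satisfy $y=xf(y)$, then $y$ has degree at most $\deg
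f$ over $\KK K'$, so $y\in\KK L$. It follows that $D$ is definable in the field
$\KK$, with parameters in $K$.

Let $w$ be the non-trivial valuation of $\KK$ with ring $\cO\cap\KK$. By Remark
\ref{Bf}, $D$ contains the maximal ideal of $w$ and is contained in its ring.
So the sets $cD$, for $c\in\KK^\times$, form a basis of neighborhoods of $0$
for the topology of $w$. By elementarity, the sets $cD(K)$, for $c\in
K^\times$, form such a basis for a $V$-topology $\tau$ on $K$, in which $D(K)$
is bounded.

The ring of $v_\tau$ in $\KK$ is $\bigcup_{c\in K}cD\subseteq\cO$, so $w$ is a
coarsening of $v_\tau$. By Lemma \ref{local} and Proposition \ref{henselian},
$\KK K_\tau$ embeds in $\FF$ over $\KK$. Hence $K_\tau$ embeds in $F$ over $K$.
Finally, $X(F)=\emptyset$, because $H$ is bad and contains no $G_\lambda$.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{main}
Let $K$ be a bounded large field and let $X$ be a smooth projective separably
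rationally connected variety over $K$. The following are equivalent:
\begin{enumerate}[(i)]
\item $X(K)\neq\emptyset$;
\item $X$ has a point in every real closure of $K$, and in the Henselization of
$K$ at every non-trivial valuation;
\item $X(K_\tau)\neq\emptyset$, for every $V$-topology $\tau$ on $K$ that is
definable in the ring language;
\item $X(K)$ is non-empty and dense in $\prod_{i\leq n}X(K_{\tau_i})$, for all
distinct $V$-topologies $\tau_1,\ldots,\tau_n$ on $K$.
\end{enumerate}
\end{theorem}

\begin{proof}
The implications (iv)$\Rightarrow$(i)$\Rightarrow$(ii) are trivial.

(ii)$\Rightarrow$(iii). If $\tau$ comes from an Archimedean absolute value,
$K_\tau$ is real closed or algebraically closed. If it comes from a rank one
valuation, $K_\tau$ is the Henselization. In the remaining case, $\tau$ comes
from a valuation ring $A$ such that $A[c]\neq K$ for all $c\in K$. Fix
homogeneous equations for $X$ with coefficients in $A$. By (ii), they have a
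non-zero solution in the residue field of every $A[c]$. Transfer this statement
to some $c\in\KK$ with $v_\tau(c)<0$. We obtain a non-trivial coarsening of
$v_\tau|_\KK$ in whose residue field $X$ has a point. As $X$ is smooth, it has a
point in the Henselization, which is $\KK K_\tau\subseteq K_\tau^\star$ by Lemma
\ref{local}. So $X(K_\tau)\neq\emptyset$.

(iii)$\Rightarrow$(iv). By Proposition \ref{topology}, there is no minimal bad
subgroup. So $\Gamma$ is good, for every choice of data in Notation \ref{data}.
Taking $r=0$, we get $X(K)\neq\emptyset$. Now let $x_i\in X(K_{\tau_i})$, for
$i\leq n$, and use as data those for which $G_{\tau_i}\neq1$. We find $x\in
X(K)$ which is linked to $x_i$ over $K_{\tau_i}$ for these $i$. By Fact
\ref{ev}, this also holds for the other $i$.

Each linking curve is defined over a finite extension $L_i\leq K_{\tau_i}$ of
$K$. Apply Lemma \ref{comb} to $D=\bigsqcup_i\Spec(L_i)$. We obtain
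$\rho:\Pp^1_K\to X$ and $s_i\in L_i$ with $\rho(s_i)=x_i$. By Fact
\ref{val facts}.(1), there are $s\in K$ arbitrarily $\tau_i$-close to $s_i$ for
all $i$, and the points $\rho(s)$ approximate $(x_i)_{i\leq n}$.
\end{proof}

\begin{corollary}
The conclusion of Theorem \ref{main} holds over every field whose absolute
Galois group is a finitely generated pro-$p$ group.
\end{corollary}

\begin{proof}
Such a field is bounded, and fields with pro-$p$ absolute Galois group are
large, by a theorem of Colliot-Th\'el\`ene and Jarden \cite{Jar}.
\end{proof}

\section{Absolute Galois groups}\label{Galois}

In this section, $K$ is a bounded large field of characteristic zero. We first
show that $\Gamma=\Gal(K)$ is projective relative to the groups $G_\tau$, in
the strong sense in which local solutions can be prescribed. There is no
restriction on the kernel of the embedding problem.

\begin{proposition}\label{embedding}
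Let $E\to Q$ be an epimorphism of finite groups with kernel $A$, and let
$\alpha:\Gamma\to Q$ be a continuous epimorphism. Assume that, for every
$V$-topology $\tau$ on $K$, we are given a continuous lift $\beta_\tau:G_\tau\to
E$ of $\alpha|_{G_\tau}$. Then $\alpha$ has a continuous lift $\beta:\Gamma\to
E$ such that $\beta|_{G_\tau}$ is $A$-conjugate to $\beta_\tau$ for every
$\tau$.
\end{proposition}

\begin{proof}
Let $L$ be the fixed field of $\ker\alpha$. Let $U$ be the open subset of the
regular representation of $E$ on which the action is free, and let
$V=(U\times\Spec(L))/E$. Over $\sep{K}$, the smooth variety $V$ becomes $U/A$,
which is unirational. So a smooth projective compactification $X$ of $V$ is SRC.

Let $K'$ be an extension of $K$. The fiber of $U\times\Spec(L)\to V$ above a
point of $V(K')$ is an $E$-torsor with an equivariant map to $\Spec(L)$. It
corresponds to an $A$-conjugacy class of lifts of $\Gal(K')\to Q$. Every class
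arises in this way since, by Hilbert's Theorem 90, the twists of $U$ are open
subsets of affine space. So let $x_\tau\in V(K_\tau)$ give the class of
$\beta_\tau$. The points of $V(K_\tau)$ that give this class are those that lift
to a finite \'etale scheme of isomorphisms. They form an open set, by Lemma
\ref{local}.(2) and the inverse function theorem for Henselian topologies (see
\cite[Section~2]{MR}).

By Theorem \ref{main}, for every finite set of topologies, there is a lift
$\beta$ with the required restrictions. As $K$ is bounded, there are only
finitely many continuous morphisms $\Gamma\to E$. So one of them works for all
$\tau$.
\end{proof}

Let $T$ be the common theory, in the ring language, of the localizations of
$K$. It is a theory of large fields. Recall from \cite{MR} that a field $F$ is
\emph{pseudo $T$-closed} if every geometrically integral variety over $F$ that
has a smooth point in each model of $T$ containing $F$ has an $F$-point.

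\begin{theorem}\label{PTC ext}
Every bounded large field $K$ of characteristic zero has a pseudo $T$-closed
extension $F$ such that the restriction $\Gal(F)\to\Gal(K)$ is an isomorphism.
\end{theorem}

\begin{proof}
Consider the extensions $F$ of $K$, of cardinality $|K|$, such that
$\Gal(F)\to\Gamma$ is an isomorphism, equipped with a $K$-embedding $F\to
K_\tau^\star$ for every $\tau$. The field $K$ is one of them, and these
conditions are preserved by unions of chains of size at most $|K|$. Each
$K_\tau^\star$ is a model of $T$. By the usual chain argument, it suffices to
show the following: if a geometrically integral variety $V$ over such an $F$
has a smooth point in every $K_\tau^\star$, then $F$ has an extension $F'$ of
the same kind, compatible with the embeddings, that contains $F(V)$.

By largeness and saturation, the embeddings extend to $F(V)$. Let
$\Pi=\Gal(F(V))$, which surjects onto $\Gamma$. By Lemma \ref{local}.(2), each
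embedding gives a section $s_\tau:G_\tau\to\Pi$. For an open normal subgroup
$N\leq\Pi$, with image $\bar N$ in $\Gamma$, consider the lifts
$\Gamma\to\Pi/N$ of $\Gamma\to\Gamma/\bar N$ whose restriction to every $G_\tau$
is conjugate to $s_\tau$ modulo $N$. They form a finite set, which is non-empty
by Proposition \ref{embedding}. An element of the inverse limit of these sets is
a section $s:\Gamma\to\Pi$. By compactness, $s|_{G_\tau}$ is conjugate to
$s_\tau$ for every $\tau$.

Let $F'$ be the fixed field of $s(\Gamma)$. Then $\Gal(F')\to\Gamma$ is an
isomorphism. Moreover, $F'$ embeds over $F(V)$ in the fixed field of
$s_\tau(G_\tau)$, and hence in $K_\tau^\star$.
\end{proof}

\begin{remark}
When all the localizations of $K$ are algebraically closed, the field $F$ is
PAC. So, in characteristic zero, Theorem \ref{PTC ext} extends the theorem of
Pillay and Walsberg \cite{PW} on the Galois groups of large simple fields to all
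bounded large fields.
\end{remark}

\end{document}
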